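\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\hh}{\mathfrak h}
\newcommand{\jj}{\mathfrak j}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\jz}{\langle z\rangle}

\begin{document}
\begin{center}{\Large\bf Two-Term Weyl Asymptotics for Sub-Laplacians\\ on Lipschitz Domains}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the eigenvalue counting function of the Dirichlet sub-Laplacian on a bounded domain of the Heisenberg group, of a three-dimensional contact sub-Riemannian manifold, or of a strictly pseudoconvex CR manifold. We prove the analogue of Weyl's two-term conjecture for every Lipschitz domain, with no hypothesis on periodic trajectories or on characteristic points. The second term is a multiple of the horizontal perimeter. Its coefficient is an integral of a spectral shift function for the half-plane magnetic Hamiltonian. The proof rests on a pointwise Weyl law whose remainder is integrable in the distance to the boundary. We also treat the Neumann condition on $C^2$ domains, and a large class of step-two Carnot groups.
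\end{abstract}

\section{Introduction}

\subsection*{Motivations}

Weyl \cite{We} conjectured that the counting function of the Laplacian on a bounded domain has a second asymptotic term, proportional to the area of the boundary. Ivrii \cite{Iv} proved this for smooth domains whose periodic billiard trajectories have measure zero. For Lipschitz domains, two-term formulas are known for averages of the counting function: the heat trace \cite{Br} and the Riesz means of positive order \cite{FL}.

Our aim is to answer the same question for sub-Laplacians, the basic example being the Dirichlet sub-Laplacian on a domain $\Omega$ of the Heisenberg group $\Hn$. The leading term, of order $\lambda^{n+1}$, goes back to M\'etivier \cite{Me}; see also \cite{CC}. Operators of this kind on closed manifolds have been analyzed microlocally in \cite{MS,Mel,Iv2,CHT}. Much less is known about the effect of a boundary. Inequalities with the sharp leading term for sums of eigenvalues are proved in \cite{St,HL}. In $\mathbb H^1$ they read
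\begin{equation}\label{HL}
\sum_l(\lambda-\lambda_l)_+\le \frac{\vol(\Omega)}{96}\,\lambda^3 .
\end{equation}
Kova\v r\'ik, Ruszkowski and Weidl \cite{KRW1,KRW2} added negative corrections to \eqref{HL}, of orders between $\lambda^2$ and $\lambda^{9/4}$ depending on the geometry. The horizontal perimeter is known to appear in the expansion of the heat content \cite{TW,RR}. To our knowledge, the second term of the counting function had not been determined, even for a ball in $\mathbb H^1$. The wave equation method meets two obstacles here. The energy surface is not compact, and the boundary usually has characteristic points, where it is tangent to the horizontal distribution.

Our problem is related to the work of Bruneau and Miranda \cite{BM} on the half-plane magnetic Hamiltonian. Its band functions tend to the Landau levels at infinity, so the states near these thresholds behave like immobile Landau states. This allowed them to reduce the spectral shift function, which involves no averaging in the energy, to a quantity attached to the Landau Hamiltonian. They decompose the resolvent into bands and single out the resonant one. They then discard a short energy window, and integrate the remaining singularity along the fiber variable at the cost of a logarithm.

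Similar steps appear in our analysis of the sub-Laplacian of $\Hn$, which is a direct integral of Landau Hamiltonians over the field strength. At energy $\lambda$, the $m$-th Landau level carries a proportion of order $m^{-2}$ of the states, and its cyclotron radius is of order $m\lambda^{-1/2}$. Hence, at distance $R\lambda^{-1/2}$ from the boundary, only a proportion $1/R$ of the states reaches the boundary by horizontal motion. We show that, up to logarithms, this improves the relative error $R^{-1}$ of the Euclidean pointwise Weyl law to $R^{-2}$. Since $R^{-2}$ is integrable, the second term comes from a layer of width $O(\lambda^{-1/2})$, where the model is the operator of \cite{BM}.

\subsection*{Dirichlet sub-Laplacian on a domain}

Let $M$ be a smooth strictly pseudoconvex CR manifold of dimension $2n+1$, without boundary. Let $\theta$ be a contact form, $\mathcal H=\ker\theta$ the horizontal bundle, and $J$ its (integrable) complex structure. We give $\mathcal H$ the Levi metric $d\theta(\cdot,J\cdot)$, assumed positive, and write $\nabla_H$ for the horizontal gradient. Put
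$$\vol:=|\theta\wedge(d\theta)^n|/n!,\qquad Q:=2n+2 .$$
Every three-dimensional contact sub-Riemannian manifold is locally of this form, with $(\theta,J)$ unique up to sign. We use $\theta$ and $J$ only locally, so all these manifolds are included.

The model case is $\Hn=\R^{2n}_z\times\R_t$. There $\vol$ is the Lebesgue measure, and an orthonormal frame and the sub-Laplacian are given by
\begin{equation}\label{Z}
Z_i:=\partial_{z_i}+\frac12\sum_{j}\omega_{ij}z_j\partial_t,\qquad L:=-\sum_{i=1}^{2n}Z_i^2,\qquad (\omega_{ij}):=\begin{pmatrix}0&I_n\\-I_n&0\end{pmatrix}.
\end{equation}

Fix a smooth positive density $\mu$ on $M$ and a relatively compact open set $\Omega\subset M$. Let $A$ be the self-adjoint operator in $L^2(\Omega,\mu)$ obtained by closing the form
\begin{equation}\label{form}
\int_\Omega|\nabla_Hf|^2\,d\mu,\qquad f\in C_0^\infty(\Omega).
\end{equation}
It has eigenvalues $\lambda_1\le\lambda_2\le\dots$ and an orthonormal basis of real eigenfunctions $\phi_l$, which are smooth in $\Omega$. The spectral function and the counting function are
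$$e(\lambda,p):=\frac{d\mu}{d\vol}(p)\sum_{\lambda_l\le\lambda}\phi_l(p)^2,\qquad N(\lambda):=\#\{l:\lambda_l\le\lambda\}=\int_\Omega e(\lambda,p)\,d\vol(p).$$

We call $\Omega$ Lipschitz if each boundary point has a smooth chart $(q,q_0)\in\R^{2n}\times\R$ in which
\begin{equation}\label{graph}
\Omega=\{\rho>0\},\qquad \rho(q,q_0)=q_0-\Lambda(q),\qquad \Lambda\ \text{Lipschitz}.
\end{equation}
If $\vol=\upsilon\,dq\,dq_0$ in this chart, the horizontal perimeter measure on $\partial\Omega$ is $d\Per=|\nabla_H\rho|\,\upsilon\,dq$. Its total mass is denoted by $\Per(\Omega)$.

\subsection*{Half-plane magnetic Hamiltonian and spectral shift}

Consider the Dirichlet realization of
\begin{equation}\label{H0}
-\partial_x^2+(-i\partial_y-bx)^2,\qquad (x,y)\in(0,\infty)\times\R .
\end{equation}
For $b=1$, its fibers are the operators $\hh(k)=-d^2/dx^2+(x-k)^2$ on $(0,\infty)$, $k\in\R$. Their eigenvalues $E_j(k)$, $j\ge1$, decrease strictly from $+\infty$ to $\mathcal E_j=2j-1$ \cite{DP}. The numbers $\mathcal E_j$ are the eigenvalues of the operator $\hh_\infty(k)$ given by the same expression on $\R$.

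Cutting the line at $0$ turns $\hh_\infty(k)$ into a copy of $\hh(k)\oplus\hh(-k)$. The spectral shift function of this pair, and its integral over the fibers, are
\begin{equation}\label{xi}
\xi(E;k):=\sum_{j\ge1}\Big({\bf 1}_{\{\mathcal E_j\le E\}}-{\bf 1}_{\{E_j(k)\le E\}}-{\bf 1}_{\{E_j(-k)\le E\}}\Big),\qquad \xi(E):=\int_0^\infty\xi(E;k)\,dk .
\end{equation}
With $\beta(b):=b/(4\pi\sinh b)$, define
\begin{equation}\label{kappa}
\kappa_0:=\frac1{\pi(n+1)!}\int_0^\infty\beta^n\,db,\qquad
\kappa_1:=\frac1{2\pi^2\Gamma(n+\frac32)}\int_0^\infty\!\!\int_0^\infty\beta^{n-1}b^{3/2}e^{-bE}\xi(E)\,dE\,db .
\end{equation}

\medskip
Section \ref{s2} contains the statements. In Section \ref{s3} we prove the pointwise Weyl law, Theorem \ref{t1}, by comparing the resolvents of $A$ and $L$ close to the real axis. In Section \ref{s4} we analyze the boundary layer and obtain the main result, Theorem \ref{t2}.

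\section{Main results}\label{s2}

\subsection{Reduction to a boundary layer}

Let $\delta(p)$ be the Carnot--Carath\'eodory distance from $p$ to $M\setminus\Omega$, with $\delta=\infty$ if $\Omega=M$. Our first theorem needs no regularity of the boundary.

\begin{theorem}\label{t1}
Let $\Omega\subset M$ be open and relatively compact. There is $C>0$ such that, for all $p\in\Omega$ and $\lambda\ge1$,
\begin{equation}\label{local}
\big|\lambda^{-n-1}e(\lambda,p)-\kappa_0\big|\le C\,\frac{\ln^4(2+R_*)}{(2+R_*)^2},\qquad R_*:=\min\{\lambda^{1/2}\delta(p),\lambda^{1/3}\}.
\end{equation}
\end{theorem}

\noindent The proof is given in Section \ref{ss35}. Integrating over $\Omega$, we obtain the following.

\begin{corollary}\label{c1}
If $\vol\{p\in\Omega:\delta(p)<r\}=O(r^\gamma)$ as $r\downarrow0$, with $0<\gamma\le1$, then
$$N(\lambda)=\kappa_0\vol(\Omega)\lambda^{n+1}+O(\lambda^{n+1-\gamma/2}),\qquad\lambda\to\infty .$$
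If $\Omega=M$ is compact, the remainder is $O(\lambda^{n+1/3}\ln^4\lambda)$.
\end{corollary}

\subsection{Spectral asymptotics}

\begin{theorem}\label{t2}
We have $0<\kappa_1<\infty$. For every relatively compact Lipschitz open set $\Omega\subset M$,
\begin{equation}\label{main}
N(\lambda)=\kappa_0\vol(\Omega)\,\lambda^{n+1}-\kappa_1\Per(\Omega)\,\lambda^{n+1/2}+o(\lambda^{n+1/2}),\qquad\lambda\to\infty .
\end{equation}
\end{theorem}

\noindent This theorem is proved in Section \ref{ss43}.

\medskip
\noindent\textbf{Remarks}
\begin{enumerate}
\item Neither term of \eqref{main} depends on $\mu$. In dimension three,
$$\kappa_0=\frac1{32},\qquad \kappa_1=\frac1{2\pi^2}\int_1^\infty\xi(E)E^{-5/2}\,dE .$$
\item Away from the Landau levels, $\xi(E)=\sum_{\mathcal E_j<E}E_j^{-1}(E)$, where $E_j^{-1}$ is the inverse function of $E_j$. By \cite[Section 3.2]{BM}, $\xi(\mathcal E_j+s)$ grows like $|\ln s|^{1/2}$ as $s\downarrow0$. These threshold singularities do not affect \eqref{main}, because the field strength is integrated over. For smooth functions of a planar magnetic Laplacian, a boundary term built from the same band functions was found in \cite{CFFH}.
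\item For $\gamma=1$, the standard Euclidean counterpart of Corollary \ref{c1} has an extra factor $\ln\lambda$; see \cite{NS}.
\end{enumerate}

\begin{corollary}\label{c2}
Let $\Omega$ be as in Theorem \ref{t2}, with $\partial\Omega\ne\emptyset$. Then P\'olya's inequality $N(\lambda)<\kappa_0\vol(\Omega)\lambda^{n+1}$ holds for all large $\lambda$, and
$$\sum_l(\lambda-\lambda_l)_+=\frac{\kappa_0\vol(\Omega)}{n+2}\lambda^{n+2}-\frac{\kappa_1\Per(\Omega)}{n+3/2}\lambda^{n+3/2}(1+o(1)).$$
In particular, the true order of the correction to \eqref{HL} is $\lambda^{5/2}$.
\end{corollary}

Both statements follow from \eqref{main} once we know that $\Per(\Omega)>0$. If $\Per(\Omega)=0$, the divergence theorem shows that all horizontal vector fields annihilate ${\bf 1}_\Omega$. Their commutators then do the same, so ${\bf 1}_\Omega$ is a.e.\ locally constant. This contradicts \eqref{graph}.

\subsection{Results for the Neumann condition and for other groups}

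The Neumann sub-Laplacian is given by the form \eqref{form} on all $f\in L^2(\Omega)$ with $\nabla_Hf\in L^2(\Omega)$. Define $\kappa_1^N$ by \eqref{xi} and \eqref{kappa}, using the eigenvalues of the Neumann fibers $\hh^N(k)$.

\begin{theorem}\label{t3}
If $\partial\Omega$ is of class $C^2$, the Neumann sub-Laplacian satisfies \eqref{local}. It also satisfies \eqref{main} with $\kappa_1$ replaced by $\kappa_1^N$, and $-\infty<\kappa_1^N<0$.
\end{theorem}

Next, let $\omega^1,\dots,\omega^{d_2}$ be linearly independent real skew-symmetric $d_1\times d_1$ matrices, with $d_2\ge1$. The fields $Z_i=\partial_{z_i}+\frac12\sum_{j,a}\omega^a_{ij}z_j\partial_{t_a}$ generate a step-two Carnot group $\mathbb G=\R^{d_1}_z\times\R^{d_2}_t$, of homogeneous dimension $Q=d_1+2d_2$. We take $L=-\sum Z_i^2$, and let $\mu=\vol$ be the Lebesgue measure. We assume that
\begin{equation}\label{MW}
\omega(b):=\sum_ab_a\omega^a\quad\text{is invertible for at least one }b\in\R^{d_2}.
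\end{equation}
This holds for $\Hn$ with any left-invariant horizontal metric, for H-type and M\'etivier groups, for free step-two groups with an even number of generators, and for products of such groups.

Let $P_s$ be the heat kernel of $L$. For a unit vector $\mathbf n\in\R^{d_1}$, let $K_{\mathbf n}(s,x)$ be the diagonal value of the Dirichlet heat kernel of $\{\mathbf n\cdot z>0\}$ at the points where $\mathbf n\cdot z=x$. Put
$$\kappa_1(\mathbf n):=\frac1{\Gamma(\frac{Q+1}2)}\int_0^\infty\big(P_1(0)-K_{\mathbf n}(1,x)\big)\,dx .$$

\begin{theorem}\label{t4}
Assume \eqref{MW}. Then $0<\kappa_1(\mathbf n)<\infty$. For every bounded Lipschitz open set $\Omega\subset\mathbb G$, the Dirichlet counting function satisfies
$$N(\lambda)=\frac{P_1(0)\vol(\Omega)}{\Gamma(\frac Q2+1)}\lambda^{Q/2}-\lambda^{(Q-1)/2}\int_{\partial\Omega}\kappa_1\Big(\frac{\nabla_H\rho}{|\nabla_H\rho|}\Big)\,d\Per+o(\lambda^{(Q-1)/2}).$$
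\end{theorem}

Our method does not cover groups such as $\mathbb H^1\times\R$, where most states do travel horizontally. Nor does it cover variable contact metrics in dimension at least five that are not Levi metrics.

\section{Estimates on the spectral function}\label{s3}

From here until Section \ref{ss44}, $A$ is either the Dirichlet operator or, if $\partial\Omega\in C^2$, the Neumann operator. In both cases the form domain embeds continuously into $L^{2Q/(Q-2)}(\Omega)$. Indeed, a partition of unity and Darboux charts reduce this statement to $\Hn$. In the Dirichlet case it is then the Folland--Stein inequality \cite{FS}. In the Neumann case, bounded $C^2$ domains of $\Hn$ are John domains \cite{MM}, and these support the Sobolev--Poincar\'e inequality with the same exponent \cite{GN}.

Since both forms are Dirichlet forms, the embedding implies \cite[Section 2.4]{Da}
\begin{equation}\label{ultra}
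\|e^{-sA}\|_{L^1\to L^2}=\|e^{-sA}\|_{L^2\to L^\infty}\le Cs^{-Q/4},\qquad0<s\le1 .
\end{equation}
In particular, the spectrum is discrete, and $e(\lambda,p)\le C\lambda^{n+1}$ for $\lambda\ge1$. In this section, constants do not depend on $p$, $\lambda$, or the parameters $R,\epsilon,\zeta$ introduced below.

\subsection{Pleijel's representation}

Let $\mathcal C_\epsilon$, $0<\epsilon<1$, be the positively oriented boundary of the square with vertices $\pm1\pm i$, with the segment from $1-i\epsilon$ to $1+i\epsilon$ removed. The next lemma is a weighted form of Pleijel's formula \cite{Pl}, which Agmon \cite{Ag} used for elliptic remainder estimates.

\begin{lemma}\label{pleijel}
Let $\nu$ be a finite positive measure on $[0,\infty)$, and let $G(\zeta):=\int(\sigma-\zeta)^{-1}d\nu(\sigma)$. Then
$$\Big|\int_{[0,1]}e^{2\sigma}d\nu(\sigma)+\frac1{2\pi i}\int_{\mathcal C_\epsilon}e^{2\zeta}G(\zeta)\,d\zeta\Big|\le C\epsilon\big(\nu(\R)+|G(1+i\epsilon)|\big).$$
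\end{lemma}

\begin{proof}
For $\sigma\ge0$, $\sigma\neq1$, Cauchy's formula gives
\begin{align*}
e^{2\sigma}{\bf 1}_{\{\sigma\le1\}}+\frac1{2\pi i}\int_{\mathcal C_\epsilon}\frac{e^{2\zeta}\,d\zeta}{\sigma-\zeta}
&=\frac1{2\pi}\int_{-\epsilon}^\epsilon\frac{e^{2+2iy}\,dy}{1-\sigma+iy}=\frac{e^2}\pi\arctan\frac\epsilon{1-\sigma}+O(\epsilon)\\
&=\frac{e^2}\pi\frac{\epsilon(1-\sigma)}{(1-\sigma)^2+\epsilon^2}+O\Big(\frac{\epsilon^2}{(1-\sigma)^2+\epsilon^2}+\epsilon\Big).
\end{align*}
The final estimate extends to $\sigma=1$ by left continuity. Integrated against $\nu$, the last two fractions give $-\epsilon\,{\rm Re}\,G(1+i\epsilon)$ and $\epsilon\,{\rm Im}\,G(1+i\epsilon)$.
\end{proof}

\subsection{Spectral properties of $L$}

We recall some standard facts \cite{Th}. The transform $\hat f(z,b)=\int e^{-ibt}f(z,t)\,dt$ turns $L$ into the Landau Hamiltonian in $\R^{2n}$ with field $b$. Its eigenvalues are $m|b|$, where $m\in\mathbb L:=\{n,n+2,n+4,\dots\}$. On radial functions it acts as
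$$S_b:=-\Delta_z+\tfrac14b^2|z|^2 .$$
Let $\ell_{m,b}(z)$ be the kernel at $(z,0)$ of the eigenprojection for $m|b|$. These functions are radial, Schwartz, and orthogonal for different $m$. With $m=n+2j$,
\begin{equation}\label{lag}
S_b\ell_{m,b}=m|b|\,\ell_{m,b},\qquad\|\ell_{m,b}\|^2=\binom{j+n-1}{j}\Big(\frac{|b|}{2\pi}\Big)^n\le m^{n-1}|b|^n .
\end{equation}
The heat kernel $P_s$ of $L$ is a positive Schwartz function of integral one, and
$$P_s(z,t)=s^{-Q/2}P_1(s^{-1/2}z,s^{-1}t),\qquad\hat P_s=\sum_{m\in\mathbb L}e^{-sm|b|}\ell_{m,b},\qquad P_1(0)=(n+1)!\,\kappa_0 .$$
Since $\langle P_1,e^{-sL}P_1\rangle=P_{s+2}(0)$, the spectral measure of the vector $P_1$ for $L$ is
\begin{equation}\label{nu0}
d\nu_0(\sigma)=e^{-2\sigma}\,d(\kappa_0\sigma^{n+1}),\qquad\sigma\ge0 .
\end{equation}

\subsection{Analysis of the resolvent of $L$ near the real axis}

Let $D_1,\dots,D_{4n}$ be the vector fields $\partial_{z_i}$ and $z_i\partial_t$. Set
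$$|Df|:=\sum_\alpha|D_\alpha f|,\qquad|D^2f|:=\sum_{\alpha,\alpha'}|D_\alpha D_{\alpha'}f|,\qquad[f]:=|f|+|Df|+|D^2f| .$$
We also write $\jz:=(1+|z|^2)^{1/2}$ and
$$B_R:=\{|z|<R,\ |t|<R^2\},\qquad g_\zeta:=(L-\zeta)^{-1}P_1,\qquad\eta:={\rm dist}(\zeta,[0,\infty)).$$
The function $g_\zeta$ is smooth, by hypoellipticity. The following bounds express that most Landau states stay close to the axis $z=0$. The first is a variant of the weighted Plancherel estimates of Hebisch \cite{He} and M\"uller--Stein \cite{MSt}. For the second we separate the resonant level; compare \cite{BM}.

\begin{proposition}\label{weighted}
For $R\ge2$, $\epsilon=R^{-2}$ and $\zeta\in\mathcal C_\epsilon$,
$$W(\zeta):=\int_{B_R}\jz^2[g_\zeta]^2\,dz\,dt\le C\min\big\{R/\eta,\ R^2\ln^3R\big\}.$$
\end{proposition}

\begin{proof}
Let $\mathcal D$ be a product of at most two fields $D_\alpha$. After Fourier transform these fields become $\partial_{z_i}$ and $ibz_i$. A product of $k$ of them is bounded relative to $S_b^{k/2}$, and by scaling the bound does not depend on $b$. Multiplication by $z_i$ adds one such factor and a factor $|b|^{-1}$. Moreover,
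$$\hat g_\zeta=\sum_m\frac{e^{-m|b|}}{m|b|-\zeta}\,\ell_{m,b},\qquad|\sigma-\zeta|\ge c(|\sigma-1|+\eta)\quad\text{for }\sigma\ge0 .$$
Put $a(b):=\min\{R,1+|b|^{-1}\}$. We absorb powers of $m|b|$ into the exponential, and obtain from \eqref{lag}
\begin{equation}\label{F}
\|\jz\widehat{\mathcal Dg_\zeta}(\cdot,b)\|_{L^2(|z|<R)}\le CF(b),\qquad F(b)^2:=a(b)^2|b|\sum_{m\in\mathbb L}\frac{e^{-m|b|}}{(|m|b|-1|+\eta)^2}.
\end{equation}

For $\sigma>0$ we have $\sum_mm^{-2}a(\sigma/m)^2\le C(1+R/\sigma)$. Substituting $\sigma=m|b|$ in each term gives
$$\int_\R F^2\,db\le C\int_0^\infty\frac{(\sigma+R)e^{-\sigma}}{(|\sigma-1|+\eta)^2}\,d\sigma\le\frac{CR}\eta .$$
By Plancherel's theorem, this proves the first bound.

For the second, choose a Schwartz function $\psi$ with $|\psi|\ge1$ on $[-1,1]$ and ${\rm supp}\,\hat\psi\subset[-1,1]$. Let $\Psi(b):=R^2|\hat\psi(R^2b)|$. Multiplication by $\psi(t/R^2)$ is a convolution in $b$, so \eqref{F} and Minkowski's inequality give
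\begin{equation}\label{conv}
W(\zeta)\le C\|\Psi*F\|^2_{L^2},\qquad\|\Psi\|_{L^1}\le C,\qquad\|\Psi\|_{L^2}\le CR .
\end{equation}

Introduce the disjoint sets on which the level $m$ is resonant,
$$I_m:=\big\{b:\ 0<|b|\le2,\ \big|m-|b|^{-1}\big|<1\big\}.$$
On $I_m$ we have $(m+1)^{-1}\le|b|\le2/m$. For $m\le R^2$, put
$$F_m(b):={\bf 1}_{I_m}(b)\,\frac{a(b)|b|^{1/2}}{|m|b|-1|+\eta}.$$
Since $\eta\ge R^{-2}$,
\begin{equation}\label{Fm}
\|F_m\|_{L^1}\le C\min\{R,m\}\,m^{-3/2}\ln R .
\end{equation}
We have $F\le F_0+\sum_{m\le R^2}F_m$, where $F_0^2$ collects the other terms of the series in \eqref{F}.

Let $|b|\le2$. The numbers $m|b|-1$ with $b\notin I_m$ have modulus at least $|b|$ and are at least $2|b|$ apart. They therefore contribute at most $Ca(b)^2/(|b|+\eta)$ to $F_0^2$. A resonant term with $m>R^2$ obeys the same bound, because then $|b|\le2\eta$. For $|b|>2$ we have $F_0^2\le Ce^{-|b|/2}$. Consequently
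\begin{equation}\label{F0}
\|\Psi*F_0\|_{L^2}^2\le C+C\int_0^2\frac{a(b)^2}{b+R^{-2}}\,db\le CR^2\ln R .
\end{equation}

Finally, let $n_m$ be the number of $m'\le R^2$ with ${\rm dist}(I_m,I_{m'})\le2R^{-2}$. For all other $m'$, the functions $\Psi*F_m$ and $\Psi*F_{m'}$ have disjoint supports. We claim that $n_m\le C(1+m^2R^{-2})$. If $m+1\ge R^2/4$, this follows from $n_m\le R^2$. Otherwise $|b|\ge4R^{-2}$ on $I_m$, and comparing reciprocals gives $|m-m'|\le2+4(m+1)^2R^{-2}$. This proves the claim. By Young's inequality and \eqref{Fm},
$$\Big\|\sum_{m\le R^2}\Psi*F_m\Big\|^2_{L^2}\le\sum_{m\le R^2}n_m\|\Psi\|^2_{L^2}\|F_m\|^2_{L^1}\le CR^2\ln^2R\sum_{m\le R^2}\frac1m\le CR^2\ln^3R .$$
Together with \eqref{conv} and \eqref{F0}, this proves the second bound.
\end{proof}

\subsection{Comparison of $A$ with $L$}

The function $g_\zeta$ extends far in the $t$ direction. We therefore need coordinates in which $M$ is close to $\Hn$ along the whole axis. The next lemma adapts the construction of Jerison and Lee \cite{JL}; for $n=1$, compare the normal form of \cite{CGK}. We call an orthonormal frame $X_1,\dots,X_{2n}$ of $\mathcal H$ unitary if $X_{n+i}=JX_i$.

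\begin{lemma}\label{coord}
Each unitary frame at $p\in\overline\Omega$ determines coordinates $(z,t)$ centered at $p$, and an extension of the frame, such that $\vol=dz\,dt$ at $p$ and
\begin{equation}\label{X}
X_i=Z_i+\sum_\alpha c_{i\alpha}D_\alpha,\qquad c_{i\alpha}\ \text{smooth},\qquad c_{i\alpha}=O(|z|^2).
\end{equation}
They depend smoothly on $p$ and on the frame, and are defined on a box $B_{r_0}$ of fixed size. The point $(z,t)$ is at Carnot--Carath\'eodory distance at most $C(|z|+|t|^{1/2})$ from $p$.
\end{lemma}

\begin{proof}
Let $T$ be the Reeb field and $\nabla$ the Tanaka--Webster connection \cite{DT}. This connection preserves $\mathcal H$, $J$, $T$ and the Levi metric, and the torsion of two horizontal vectors is a multiple of $T$.

Transport the frame parallelly along the Reeb orbit $\Upsilon(t)$ through $p$. Give the coordinates $(z,t)$ to the point $\exp^\nabla_{\Upsilon(t)}(\sum z_iX_i)$, and extend the frame by parallel transport along these geodesics. Then
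$$Y:=\sum_iz_i\partial_{z_i}=\sum_iz_iX_i .$$
The geodesics are horizontal and have length $|z|$. Also, $\Upsilon(t)$ is at distance $O(|t|^{1/2})$ from $p$, since $\mathcal H$ has step two. This gives the last assertion.

Let $(\theta^1,\dots,\theta^{2n},\theta)$ be the coframe dual to $(X_1,\dots,X_{2n},T)$. Then $d\theta=\frac12\sum\omega_{ij}\theta^i\wedge\theta^j$. On the axis $z=0$ we have $X_i=\partial_{z_i}$ and $T=\partial_t$, so $\vol=dz\,dt$ there. On the axis we also have $\nabla_{X_j}X_k=0$, so $[X_j,X_k]$ is a multiple of $T$. Hence
$$d\theta^i(\partial_{z_j},\partial_{z_k})=O(|z|),\qquad\theta^i(\partial_t)=O(|z|).$$
By Cartan's formula, the Lie derivatives of $\theta^i$ and $\theta$ along $Y$ are $dz_i+\iota_Yd\theta^i$ and $\sum\omega_{ij}z_i\theta^j$. The first identity gives $(Y+1)\theta^i(\partial_{z_k})=\delta_{ik}+O(|z|^2)$. Integrating along rays, we get $\theta^i(\partial_{z_k})=\delta_{ik}+O(|z|^2)$. The second identity then gives
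$$(Y+1)\theta(\partial_{z_k})=\sum_i\omega_{ik}z_i+O(|z|^3),\qquad Y\theta(\partial_t)=O(|z|^2).$$
Thus $\theta(\partial_{z_k})=\frac12\sum_i\omega_{ik}z_i+O(|z|^3)$ and $\theta(\partial_t)=1+O(|z|^2)$. By \eqref{Z},
$$Z_k=\sum_i\theta^i(Z_k)X_i+\theta(Z_k)T=X_k+\sum_iO(|z|^2)X_i+O(|z|^3)T .$$
The $\partial_t$-component of $X_i$ is $O(|z|)$. So $X_k-Z_k$ has $\partial_z$-components $O(|z|^2)$ and $\partial_t$-component $O(|z|^3)$. By Taylor's formula this is \eqref{X}. Uniformity follows from the compactness of the bundle of unitary frames over $\overline\Omega$.
\end{proof}

Put $h:=\lambda^{-1/2}$, and write $\mu=\jj\,dz\,dt$ in these coordinates. Let $\Omega_h$ be the set of $(z,t)\in B_{r_0/h}$ such that the point $(hz,h^2t)$ lies in $\Omega$. Define an isometry $U:L^2(\Omega_h)\to L^2(\Omega,\mu)$ by
$$(Uf)(z,t):=h^{-Q/2}\jj(z,t)^{-1/2}f(z/h,t/h^2),$$
extended by zero outside the chart. For $f\in C_0^\infty(\Omega_h)$ we have $h^2AUf=UL_hf$, where $L_h$ is a differential operator.

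Conjugation by $\jj^{1/2}$ turns the expression of $A$ into $\sum X_i^*X_i+V$, where the adjoints refer to $dz\,dt$ and $V$ is smooth. By \eqref{X}, the difference between this operator and $L$ has the form $\sum O(|z|^2)D_\alpha D_{\alpha'}+\sum O(|z|)D_\alpha+O(1)$. After rescaling,
\begin{equation}\label{Lh}
|(L_h-L)f|\le Ch^2\big(|z|^2|D^2f|+|z||Df|+|f|\big).
\end{equation}

Fix a real $\chi_0\in C_0^\infty(-1,1)$ equal to $1$ on $[-\frac14,\frac14]$. For $R>0$ with $B_R\subset\Omega_h$, set
$$\chi(z,t):=\chi_0(|z|^2/R^2)\,\chi_0(|t|/R^2),\qquad\mathcal Mf:=L_h(\chi f)-\chi Lf .$$
Define also
$$c_l:=h^{Q/2}\jj(0)^{1/2}\phi_l(p),\qquad u_s:=\sum_le^{-sh^2\lambda_l}c_l\phi_l,\quad s>0 .$$
The series converges by \eqref{ultra}. Since $\jj(0)=(d\mu/d\vol)(p)$,
\begin{equation}\label{cl}
\sum_{h^2\lambda_l\le E}c_l^2=h^Qe(E\lambda,p).
\end{equation}
Now differentiate $e^{-(s_1-s)h^2A}U(\chi P_s)$ in $s$, and use that $\langle\phi_l,U(\chi P_s)\rangle\to c_l$ as $s\downarrow0$. This gives the Duhamel formula
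\begin{equation}\label{duh}
u_{s_1}=e^{-(s_1-s_0)h^2A}U(\chi P_{s_0})-\int_0^{s_0}e^{-(s_1-s)h^2A}U\mathcal MP_s\,ds,\qquad0<s_0\le s_1 .
\end{equation}
We estimate the integrand with the following consequence of \eqref{ultra}:
\begin{equation}\label{ultra2}
\|e^{-sh^2A}Uf\|\le Cs^{-Q/4}\|f\|_{L^1},\qquad0<s\le h^{-2}.
\end{equation}

\subsection{Proof of Theorem \ref{t1}}\label{ss35}

Let $R:=cR_*$. By Lemma \ref{coord}, we can fix $c\in(0,1)$ so that $B_R\subset\Omega_h$. If $R<2$, then \eqref{local} follows from $e(\lambda,p)\le C\lambda^{n+1}$. So we may assume
$$R\ge2,\qquad h^2\le R^{-3},$$
the second inequality being a consequence of $R\le\lambda^{1/3}$. The cutoff satisfies $|D\chi|\le C|z|R^{-2}$ and $|D^2\chi|\le CR^{-2}$. Since $\mathcal Mf=[L,\chi]f+(L_h-L)(\chi f)$, estimate \eqref{Lh} yields
\begin{equation}\label{M}
|(L_h-L)(\chi f)|\le CR^{-3}\jz^2[f]\,{\bf 1}_{B_R},\qquad|\mathcal Mf|\le CR^{-2}\jz[f]\,{\bf 1}_{B_R}.
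\end{equation}

We first replace $u_1$ by $w:=U(\chi P_1)$. For $\frac12\le s\le1$, \eqref{M} gives $\|\mathcal MP_s\|_{L^2}\le CR^{-2}$. For $0<s\le\frac12$, write
$$\mathcal MP_s=\chi(L_h-L)P_s+[L_h,\chi]P_s .$$
By \eqref{Lh} and scaling, the first term has $L^1$ norm at most $Ch^2$. The second is bounded by $C(P_s+|DP_s|)$ and vanishes on $B_{R/2}$. Since $P_1$ is Schwartz, its $L^1$ norm is at most $CR^{-2}$. Thus \eqref{duh}, with $s_0=s_1=1$, and \eqref{ultra2} give $\|u_1-w\|\le CR^{-2}$.

Let $\nu$ be the spectral measure of $w$ for $h^2A$. By \eqref{cl}, $h^Qe(\lambda,p)=\|e^{h^2A}{\bf 1}_{[0,1]}(h^2A)u_1\|^2$. As $\|w\|\le C$, we conclude that
\begin{equation}\label{red}
h^Qe(\lambda,p)=\int_{[0,1]}e^{2\sigma}d\nu(\sigma)+O(R^{-2}).
\end{equation}

We now compare the Stieltjes transforms $G$ and $G_0$ of $\nu$ and $\nu_0$ on $\mathcal C_\epsilon$, where $\epsilon=R^{-2}$. With $r_\zeta:=\mathcal Mg_\zeta$,
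$$(h^2A-\zeta)^{-1}w=U(\chi g_\zeta)-(h^2A-\zeta)^{-1}Ur_\zeta .$$
Since $A$ is real, its resolvent is symmetric for the bilinear pairing $\int ff'\,d\mu$. We apply the last identity twice and use $G_0(\zeta)=\int P_1g_\zeta$. This gives
\begin{equation}\label{GG}
G(\zeta)-G_0(\zeta)=\int(\chi^2-1)P_1g_\zeta-\int\chi g_\zeta\,r_\zeta+\int_\Omega(Ur_\zeta)\,(h^2A-\zeta)^{-1}Ur_\zeta\,d\mu .
\end{equation}
The first term is $O(R^{-2}/\eta)$, because $\|g_\zeta\|\le C/\eta$ and $P_1$ is Schwartz. For the second, integration by parts gives
$$\int\chi g_\zeta\,[L,\chi]g_\zeta=\sum_i\int(Z_i\chi)^2g_\zeta^2 .$$
By \eqref{M} and the first bound of Proposition \ref{weighted}, the second term is therefore at most $CR^{-3}W(\zeta)\le CR^{-2}/\eta$ in modulus. The third is at most $\|r_\zeta\|^2/\eta\le CR^{-4}W(\zeta)/\eta$, and here we use the second bound of the proposition. Altogether,
$$|G(\zeta)-G_0(\zeta)|\le CR^{-2}\eta^{-1}\ln^3R,\qquad\zeta\in\mathcal C_\epsilon .$$

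The density of $\nu_0$ is smooth near $1$, so $|G_0(1+i\epsilon)|\le C$. Also $\int_{\mathcal C_\epsilon}\eta^{-1}|d\zeta|\le C\ln R$. Lemma \ref{pleijel}, applied to $\nu$ and to $\nu_0$, now gives
$$\int_{[0,1]}e^{2\sigma}d\nu-\int_{[0,1]}e^{2\sigma}d\nu_0=O(R^{-2}\ln^4R).$$
By \eqref{nu0} the second integral equals $\kappa_0$. Together with \eqref{red}, this proves \eqref{local} for both boundary conditions. \qed

\subsection*{Proof of Corollary \ref{c1}}

Theorem \ref{t1} implies
\begin{equation}\label{dom}
|h^Qe(\lambda,p)-\kappa_0|\le C\big(1+\delta(p)/h\big)^{-7/4}+Ch^{7/6}.
\end{equation}
Decompose $\Omega$ dyadically according to the size of $\delta/h$. The integral of the right-hand side is at most $C\sum_{l\ge0}2^{-7l/4}(2^lh)^\gamma+Ch^{7/6}=O(h^\gamma)$. If $\Omega=M$, integrate \eqref{local} with $R_*=\lambda^{1/3}$. \qed

\section{Asymptotic behavior of the counting function}\label{s4}

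\subsection{Blow-up at the boundary}

Let $L_+$ be the realization of $L$ in the half-space $\{z_1>0\}$, with the same boundary condition as $A$. Its heat kernel is smooth in the open half-space, by hypoellipticity. Left translations commute with the fields $Z_i$, so the diagonal value of this kernel depends only on $s$ and $x=z_1$. We call it $K(s,x)$. By the spectral theorem,
$$K(s,x)=\int_{[0,\infty)}e^{-sE}\,d_Ee_+(E,x),$$
where $e^{-2E}d_Ee_+(E,x)$ is the spectral measure of the heat kernel at time one, with one variable fixed. Dilations give
\begin{equation}\label{scal}
e_+(E,x)=E^{n+1}e_+(1,E^{1/2}x).
\end{equation}
They also make $L_+$ unitarily equivalent to each of its positive multiples. Since the Hilbert space is separable, $L_+$ has no positive eigenvalue. Thus $e_+(\cdot,x)$ is continuous on $(0,\infty)$. For $x=\infty$ we put $K(s,\infty):=P_s(0)$ and $e_+(E,\infty):=\kappa_0E^{n+1}$.

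\begin{proposition}\label{blow}
In a chart \eqref{graph}, let $\Lambda$ be differentiable at $q$, and let $\tau>0$. Put $p_h:=(q,\Lambda(q)+h\tau)$ for $h\ge0$. Then
$$\lim_{h\downarrow0}h^Qe(h^{-2},p_h)=e_+(1,x),\qquad x:=\frac\tau{|\nabla_H\rho(p_0)|}\in(0,\infty].$$
\end{proposition}

\begin{proof}
Choose a smooth unitary frame near $p_0$ with $\nabla_H\rho(p_0)=|\nabla_H\rho(p_0)|X_1(p_0)$. Use the coordinates of Lemma \ref{coord} centered at $p_h$. Since $\rho$ is differentiable at $p_0$, the value of $\rho/h$ at the point $(hz,h^2t)$ tends to $\tau+|\nabla_H\rho(p_0)|z_1$, locally uniformly in $(z,t)$.

Set $\Omega_0:=\{z_1>-x\}$. For small $h$, any given compact subset of $\Omega_0$ lies in $\Omega_h$, and any given compact set disjoint from $\overline{\Omega_0}$ is disjoint from $\Omega_h$. Let $L_0$ be the realization of $L$ in $\Omega_0$. It is a left translate of $L_+$ if $x<\infty$, and equals $L$ if $x=\infty$.

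We shall use two properties of $\Omega_0$. First, if $v$ and all $Z_iv$ belong to $L^2(\Hn)$ and $v=0$ outside $\Omega_0$, then $v$ lies in the Dirichlet form domain. Second, the restrictions of functions in $C_0^\infty(\Hn)$ are a core for the Neumann form. Both follow by a small left translation in the $z_1$ direction, followed by a cutoff and a group mollification.

Let $f\in C_0^\infty(\Omega_0)$ be real, and let $\lambda_0>0$. We claim that
\begin{equation}\label{res}
\langle Uf,(h^2A+\lambda_0)^{-1}Uf\rangle\longrightarrow\langle f,(L_0+\lambda_0)^{-1}f\rangle .
\end{equation}
For $(z,t)\in\Omega_h$, put
$$v_h(z,t):=h^{Q/2}\jj(0)^{1/2}\big((h^2A+\lambda_0)^{-1}Uf\big)(hz,h^2t),\qquad\jj_h(z,t):=\jj(hz,h^2t)/\jj(0).$$
Let $X_i^h$ be the field $hX_i$ in the rescaled variables. Then $X_i^h\to Z_i$ and $\jj_h\to1$ locally in $C^\infty$, and
\begin{equation}\label{weak}
\int_{\Omega_h}\Big(\sum_iX_i^hv_h\,X_i^h\varphi+\lambda_0v_h\varphi\Big)\jj_h=\int f\varphi\,\jj_h^{1/2}
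\end{equation}
for small $h$. Here $\varphi\in C_0^\infty(\Omega_0)$ in the Dirichlet case, and $\varphi\in C_0^\infty(\Hn)$ in the Neumann case.

The energy estimate shows that ${\bf 1}_{\Omega_h}v_h$ and ${\bf 1}_{\Omega_h}X_i^hv_h$ are bounded in $L^2(\Hn)$. Let $v$ and $v^{(i)}$ be weak limits along a subsequence. They vanish outside $\Omega_0$, and $v^{(i)}=Z_iv$ in $\Omega_0$. In the Dirichlet case, extension by zero commutes with $X^h_i$, so this equality holds in all of $\Hn$. Hence $v$ belongs to the form domain of $L_0$ in both cases. Passing to the limit in \eqref{weak} gives $v=(L_0+\lambda_0)^{-1}f$, which proves \eqref{res}.

Since $\lambda_0$ is arbitrary and $\|Uf\|=\|f\|$, the spectral measures in \eqref{res} converge weakly. Therefore
$$\|e^{-sh^2A}Uf\|\longrightarrow\|e^{-sL_0}f\|,\qquad s>0 .$$

It remains to replace $f$ by a point mass. Fix $s_1>0$, and take $R=\min\{1,x/2\}$ in the definition of $\chi$. As in Section \ref{ss35}, $\|\mathcal MP_s\|_{L^1}$ is bounded uniformly in small $h$ and $s$. By \eqref{duh} and \eqref{ultra2}, for small $s_0$,
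$$\limsup_{h\downarrow0}\Big|\,\|u_{s_1}\|-\|e^{-(s_1-s_0)L_0}(\chi P_{s_0})\|\,\Big|\le Cs_0,$$
where $C$ does not depend on $s_0$. As $s_0\downarrow0$, the functions $\chi P_{s_0}$ form an approximate identity at the origin. The square of the second norm therefore tends to $K(2s_1,x)$. Hence $\|u_{s_1}\|^2\to K(2s_1,x)$ for every $s_1>0$.

By \eqref{cl}, this says that the Laplace transforms of the measures $h^Qd_Ee(Eh^{-2},p_h)$ converge to that of $d_Ee_+(E,x)$. The limit measure has no atom at $E=1$, so the continuity theorem for Laplace transforms completes the proof.
\end{proof}

Apply the proposition and \eqref{dom} at a non-characteristic boundary point of a Euclidean ball in $\Hn$. We obtain
\begin{equation}\label{int}
|e_+(1,x)-\kappa_0|\le C(1+x)^{-7/4},\qquad x>0 .
\end{equation}

\subsection{The half-space coefficient}

\begin{proposition}\label{coef}
The integral $\mathcal I:=\int_0^\infty(\kappa_0-e_+(1,x))\,dx$ equals $\kappa_1$ in the Dirichlet case and $\kappa_1^N$ in the Neumann case. Moreover, $\kappa_1^N<0<\kappa_1$.
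\end{proposition}

\begin{proof}
By \eqref{scal}, \eqref{int} and Fubini's theorem,
\begin{equation}\label{heat}
\int_0^\infty\big(P_1(0)-K(1,x)\big)dx=\int_0^\infty e^{-E}\int_0^\infty\big(\kappa_0E^{n+1}-e_+(E,x)\big)dx\,dE=\Gamma(n+\tfrac32)\,\mathcal I,
\end{equation}
and all these integrals converge absolutely.

Write $x=z_1$, $y=z_{n+1}$, and replace $t$ by $t-xy/2$. Then $Z_1=\partial_x$ and $Z_{n+1}=\partial_y-x\partial_t$. After Fourier transform in $t$, the operator $L_+$ becomes the sum of \eqref{H0} and a Landau Hamiltonian in $2n-2$ variables. At time one, the heat kernel of the latter has diagonal value $\beta(b)^{n-1}$. A Fourier transform in $y$ and a scaling now give
$$K(1,x)=\frac1{2\pi^2}\int_0^\infty\!\!\int_\R\beta(b)^{n-1}\,b\;e^{-b\hh(k)}(b^{1/2}x,b^{1/2}x)\,dk\,db .$$
In the Neumann case $\hh$ stands for $\hh^N$ here and below. The same formula with $\hh_\infty$ gives $P_1(0)$.

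The Dirichlet heat kernel of a fiber is pointwise at most both the whole-line kernel and the Neumann kernel. By \eqref{heat} and Tonelli's theorem, each of these two non-negative differences is integrable in $(x,k,b)$ with the above weight. We may therefore integrate in $x$ first, for either boundary condition. Combining $k$ with $-k$ by the reflection $x\mapsto-x$, we find
$$\Gamma(n+\tfrac32)\,\mathcal I=\frac1{2\pi^2}\int_0^\infty\!\!\int_0^\infty\beta^{n-1}b^{1/2}\Big(\Tr e^{-b\hh_\infty(k)}-\Tr e^{-b\hh(k)}-\Tr e^{-b\hh(-k)}\Big)dk\,db .$$
The expression in parentheses equals $b\int_0^\infty e^{-bE}\xi(E;k)\,dE$. By Dirichlet--Neumann bracketing, $\xi(E;k)\ge0$ in the Dirichlet case and $\xi(E;k)\le0$ in the Neumann case. Tonelli's theorem then gives the formula in \eqref{kappa}.

In the Dirichlet case $E_1(\pm k)>1$, so $\xi(E;k)=1$ for $E$ slightly above $1$. In the Neumann case $E_1(0)=1$, and $E_1'(0)<0$ by the Feynman--Hellmann formula. Hence $\xi(E;k)\le-1$ for small $k>0$ and $E_1(k)<E<1$. Both inequalities are therefore strict.
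\end{proof}

\subsection{Proof of Theorems \ref{t2} and \ref{t3}}\label{ss43}

We have to show that
\begin{equation}\label{goal}
\frac1h\int_\Omega\big(\kappa_0-h^Qe(h^{-2},p)\big)\,d\vol(p)\longrightarrow\mathcal I\,\Per(\Omega),\qquad h\downarrow0 .
\end{equation}
Take a finite smooth partition of unity on $\overline\Omega$, each member of which is compactly supported either in $\Omega$ or in a chart \eqref{graph}. By \eqref{dom}, members of the first kind contribute $O(h^{1/6})$.

For a member $\varphi$ of the second kind, put $p_h=(q,\Lambda(q)+h\tau)$. Its contribution is
$$\int_{\R^{2n}}\int_0^\infty(\varphi\upsilon)(p_h)\big(\kappa_0-h^Qe(h^{-2},p_h)\big)\,d\tau\,dq .$$
On the support of the integrand, $q$ is bounded and $\tau\le C/h$. Moreover $\delta(p_h)\ge ch\tau$ there, since $\Lambda$ is Lipschitz and the Carnot--Carath\'eodory distance dominates a Riemannian one. By \eqref{dom}, the region $\tau>h^{-2/3}$ contributes $O(h^{1/6})$. In the remaining region the integrand is bounded by $C(1+\tau)^{-7/4}$.

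By Rademacher's theorem, Proposition \ref{blow} applies for almost every $q$. Dominated convergence gives the limit
$$\int_{\R^{2n}}(\varphi\upsilon)(p_0)\int_0^\infty\Big(\kappa_0-e_+\Big(1,\frac\tau{|\nabla_H\rho(p_0)|}\Big)\Big)d\tau\,dq=\mathcal I\int_{\partial\Omega}\varphi\,d\Per .$$
Indeed, the inner integral equals $\mathcal I\,|\nabla_H\rho(p_0)|$. This remains true at characteristic points, where both quantities vanish. Summing over $\varphi$ proves \eqref{goal}, and Proposition \ref{coef} identifies the constant. \qed

\subsection{Proof of Theorem \ref{t4}}\label{ss44}

On $\mathbb G$ we use the left translation by $p$ as coordinate system, so that $L_h=L$. The bound \eqref{ultra} holds by domain monotonicity of the heat kernel. The function $P_1$ is again Schwartz \cite{FS2}. Formula \eqref{nu0} holds with $n+1$ replaced by $Q/2$ and with $\kappa_0:=P_1(0)/\Gamma(\frac Q2+1)$.

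In place of Proposition \ref{weighted}, we prove that there is $\vartheta\in(0,1)$ such that
\begin{equation}\label{Wg}
\widetilde W(\zeta):=\int_{|z|<R}\jz^2\Big(|g_\zeta|^2+\sum_i|Z_ig_\zeta|^2\Big)dz\,dt\le\frac{CR^{2-\vartheta}}\eta
\end{equation}
for $R\ge2$, $0<\epsilon<1$ and $\zeta\in\mathcal C_\epsilon$.

The Fourier transform in $t$ turns $L$ into $S_b-i(\omega(b)z)\cdot\nabla_z$, where now $S_b:=-\Delta_z+\frac14|\omega(b)z|^2$. The second term generates rotations which commute with $S_b$ and fix the origin. Hence $\hat P_s(z,b)=e^{-sS_b}(z,0)$ and $\hat g_\zeta=(S_b-\zeta)^{-1}\hat P_1$.

In suitable orthonormal coordinates, $S_b$ is a sum of commuting one-dimensional oscillators. So a product of at most two of the operators $\partial_{z_i}$ and $(\omega(b)z)_i$ is bounded relative to $1+S_b$, uniformly in $b$. By \eqref{MW}, $\det\omega(b)$ is a non-zero polynomial, and $|z|\le\|\omega(b)^{-1}\|\,|\omega(b)z|$ for almost every $b$. Since $\min\{R,1+\|\omega(b)^{-1}\|\}^2\le R^{2-\vartheta}(1+\|\omega(b)^{-1}\|^\vartheta)$, we get
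\begin{equation}\label{Wg2}
\widetilde W(\zeta)\le CR^{2-\vartheta}\int_0^\infty\frac{(1+\sigma)^2e^{-2\sigma}}{|\sigma-\zeta|^2}\,d(\mathfrak m_0+\mathfrak m_\vartheta)(\sigma).
\end{equation}
Here $\mathfrak m_\vartheta$ is the positive measure determined by
$$\int e^{-s\sigma}d\mathfrak m_\vartheta(\sigma)=\int_{\R^{d_2}}\|\omega(b)^{-1}\|^\vartheta e^{-sS_b}(0,0)\,db=C_\vartheta\,s^{\vartheta-Q/2},$$
where the last equality follows by scaling.

Mehler's formula gives $e^{-S_b}(0,0)\le Ce^{-c|b|}$, and Cramer's rule gives $\|\omega(b)^{-1}\|\le C|b|^{d_1-1}/|\det\omega(b)|$. Small negative powers of a non-zero polynomial are locally integrable. By homogeneity, $C_\vartheta$ is therefore finite for small $\vartheta\ge0$. Then $d\mathfrak m_\vartheta$ is a multiple of $\sigma^{Q/2-\vartheta-1}d\sigma$, and \eqref{Wg2} implies \eqref{Wg}.

Now repeat Section \ref{ss35} with $R=c\lambda^{1/2}\delta(p)\ge2$. Here $\mathcal M=[L,\chi]$, with $|Z_i\chi|\le C|z|R^{-2}$ and $|L\chi|\le CR^{-2}$. Formulas \eqref{red} and \eqref{GG} hold as before, and \eqref{Wg} gives
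$$|G(\zeta)-G_0(\zeta)|\le C\eta^{-1}\big(R^{-2}+R^{-4}\widetilde W(\zeta)\big)\le C\big(R^{-2}\eta^{-1}+R^{-2-\vartheta}\eta^{-2}\big).$$
Lemma \ref{pleijel}, with $\epsilon=R^{-1-\vartheta/2}$, yields
$$|h^Qe(\lambda,p)-\kappa_0|\le C\big(1+\delta(p)/h\big)^{-1-\vartheta/2}.$$

This integrable bound takes the place of \eqref{dom} and \eqref{int}. The proof of Proposition \ref{blow} applies with the frame $Z_i$ and with $\Omega_0=\{\mathbf n\cdot z>-x\}$, where $\mathbf n$ is the direction of $\nabla_H\rho(p_0)$. The computation \eqref{heat}, with $n+1$ replaced by $Q/2$, shows that the corresponding integral $\mathcal I$ equals $\kappa_1(\mathbf n)$ and is finite. The argument of Section \ref{ss43} then gives the asymptotic formula.

Finally, $K_{\mathbf n}(1,x)\le P_1(0)$ by domain monotonicity. Under the diffusion generated by $L$, the coordinate $\mathbf n\cdot z$ is a one-dimensional Brownian motion. Started at $x$, it stays positive up to time $\frac12$ with probability at most $Cx$. The semigroup property gives $K_{\mathbf n}(1,x)\le Cx\|P_{1/2}\|_\infty$, and therefore $\kappa_1(\mathbf n)>0$. \qed

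\begin{thebibliography}{99}
\small
\bibitem{Ag} S. Agmon, Asymptotic formulas with remainder estimates for eigenvalues of elliptic operators, Arch. Rational Mech. Anal. 28 (1968).
\bibitem{Br} R. M. Brown, The trace of the heat kernel in Lipschitz domains, Trans. Amer. Math. Soc. 339 (1993).
\bibitem{BM} V. Bruneau, P. Miranda, Threshold singularities of the spectral shift function for a half-plane magnetic Hamiltonian, J. Funct. Anal. 274 (2018).
\bibitem{CGK} El-H. Chakir El-Alaoui, J.-P. Gauthier, I. Kupka, Small sub-Riemannian balls on $\R^3$, J. Dynam. Control Systems 2 (1996).
\bibitem{CC} H. Chen, H.-G. Chen, Estimates of Dirichlet eigenvalues for a class of sub-elliptic operators, Proc. London Math. Soc. 122 (2021).
\bibitem{CHT} Y. Colin de Verdi\`ere, L. Hillairet, E. Tr\'elat, Spectral asymptotics for sub-Riemannian Laplacians, I, Duke Math. J. 167 (2018).
\bibitem{CFFH} H. D. Cornean, S. Fournais, R. L. Frank, B. Helffer, Sharp trace asymptotics for a class of 2D-magnetic operators, Ann. Inst. Fourier 63 (2013).
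\bibitem{Da} E. B. Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge University Press, 1989.
\bibitem{DP} S. De Bi\`evre, J. V. Pul\'e, Propagating edge states for a magnetic Hamiltonian, Math. Phys. Electron. J. 5 (1999).
\bibitem{DT} S. Dragomir, G. Tomassini, \emph{Differential Geometry and Analysis on CR Manifolds}, Birkh\"auser, 2006.
\bibitem{FS} G. B. Folland, E. M. Stein, Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group, Comm. Pure Appl. Math. 27 (1974).
\bibitem{FS2} G. B. Folland, E. M. Stein, \emph{Hardy Spaces on Homogeneous Groups}, Princeton University Press, 1982.
\bibitem{FL} R. L. Frank, S. Larson, Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains, Invent. Math. 241 (2025).
\bibitem{GN} N. Garofalo, D.-M. Nhieu, Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces, Comm. Pure Appl. Math. 49 (1996).
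\bibitem{HL} A. M. Hansson, A. Laptev, Sharp spectral inequalities for the Heisenberg Laplacian, in \emph{Groups and Analysis}, London Math. Soc. Lecture Note Ser. 354, 2008.
\bibitem{He} W. Hebisch, Multiplier theorem on generalized Heisenberg groups, Colloq. Math. 65 (1993).
\bibitem{Iv} V. Ivrii, Second term of the spectral asymptotic expansion of the Laplace--Beltrami operator on manifolds with boundary, Funct. Anal. Appl. 14 (1980).
\bibitem{Iv2} V. Ivrii, \emph{Microlocal Analysis and Precise Spectral Asymptotics}, Springer, 1998.
\bibitem{JL} D. Jerison, J. M. Lee, Intrinsic CR normal coordinates and the CR Yamabe problem, J. Differential Geom. 29 (1989).
\bibitem{KRW1} H. Kova\v r\'ik, B. Ruszkowski, T. Weidl, Spectral estimates for the Heisenberg Laplacian on cylinders, in \emph{Functional Analysis and Operator Theory for Quantum Physics}, European Mathematical Society, 2017.
\bibitem{KRW2} H. Kova\v r\'ik, B. Ruszkowski, T. Weidl, Melas-type bounds for the Heisenberg Laplacian on bounded domains, J. Spectr. Theory 8 (2018).
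\bibitem{Mel} R. B. Melrose, The wave equation for a hypoelliptic operator with symplectic characteristics of codimension two, J. Analyse Math. 44 (1984/85).
\bibitem{MS} A. Menikoff, J. Sj\"ostrand, On the eigenvalues of a class of hypoelliptic operators, Math. Ann. 235 (1978).
\bibitem{Me} G. M\'etivier, Fonction spectrale et valeurs propres d'une classe d'op\'erateurs non elliptiques, Comm. Partial Differential Equations 1 (1976).
\bibitem{MM} R. Monti, D. Morbidelli, Regular domains in homogeneous groups, Trans. Amer. Math. Soc. 357 (2005).
\bibitem{MSt} D. M\"uller, E. M. Stein, On spectral multipliers for Heisenberg and related groups, J. Math. Pures Appl. 73 (1994).
\bibitem{NS} Yu. Netrusov, Yu. Safarov, Weyl asymptotic formula for the Laplacian on domains with rough boundaries, Comm. Math. Phys. 253 (2005).
\bibitem{Pl} \AA. Pleijel, On a theorem by P. Malliavin, Israel J. Math. 1 (1963).
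\bibitem{RR} L. Rizzi, T. Rossi, Heat content asymptotics for sub-Riemannian manifolds, J. Math. Pures Appl. 148 (2021).
\bibitem{St} R. S. Strichartz, Estimates for sums of eigenvalues for domains in homogeneous spaces, J. Funct. Anal. 137 (1996).
\bibitem{Th} S. Thangavelu, \emph{Harmonic Analysis on the Heisenberg Group}, Birkh\"auser, 1998.
\bibitem{TW} J. Tyson, J. Wang, Heat content and horizontal mean curvature on the Heisenberg group, Comm. Partial Differential Equations 43 (2018).
\bibitem{We} H. Weyl, \"Uber die Randwertaufgabe der Strahlungstheorie und asymptotische Spektralgesetze, J. Reine Angew. Math. 143 (1913).
\end{thebibliography}

\end{document}
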